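# Approximate Steiner Trees for Graph Metrics in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Steiner tree problem on inputs given as sparse weighted graphs. Since 1988, the best approximation ratio known in near-linear time has been $2$, while much slower algorithms reach $\ln 4+\varepsilon\approx1.39$. We describe a randomized algorithm that, for every fixed $\varepsilon>0$, finds a $(\ln 4+\varepsilon)$-approximate Steiner tree in any graph with $n$ vertices and $m$ edges in expected time $O(m\log^6 n)$. The algorithm is a local search that makes many improvements at once, and it finds them by pruned Dijkstra searches started in random order. We also obtain the same ratio in RNC.

## 1. Introduction

This paper is about connecting a set of terminals in a large graph as cheaply as possible. Good approximation algorithms for this problem are known, but they examine tuples of points in the shortest path metric of the graph. For a sparse graph, just writing down that metric takes quadratic time. We show that their guarantee can be obtained while looking at the metric only through a polylogarithmic number of near-linear time searches.

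### 1.1. Steiner trees

Let $G=(V,E)$ be a connected undirected graph with $n$ vertices, $m$ edges and non-negative edge lengths, and let $d$ be its shortest path distance. Given a set $R\subseteq V$ of at least two **terminals**, a **Steiner tree** is a tree in $G$ that contains $R$. We write $\mathrm{OPT}$ for the minimum length of such a tree. Approximating it within a factor better than $96/95$ is NP-hard [CC08].

A minimum spanning tree of the metric $(R,d)$ gives a $2$-approximation [KMB81], and Mehlhorn [Meh88] showed how to compute it in $O(m+n\log n)$ time. Zelikovsky [Zel93a] was the first to go below $2$. His ratio is $11/6$, and it can be attained in $O(m|R|+n|R|^2+n\log n)$ time [Zel93b]. Later work includes the ratio $5/3+\varepsilon$ of Prömel and Steger [PS00], which also holds in RNC, and the ratio $1.55$ of Robins and Zelikovsky [RZ05]. The best published ratio is $\ln4+\varepsilon$, due to Byrka *et al.* [BGRS13] (see [MTV26] for a recent account). Goemans *et al.* [GORZ12] reached it by a second method, and Traub and Zenklusen [TZ22] by a third, based on local search. These three algorithms run in polynomial time, with an exponent that grows as $\varepsilon$ shrinks.

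Near-linear time approximation schemes exist for planar graphs [BKM09] and for doubling metrics [BG21]. For general graphs, as far as we know, it has been open whether *any* constant ratio below $2$ is possible in near-linear time.

### 1.2. Searching a graph in random order

Our starting point is the algorithm of Eppstein, Har-Peled and Sidiropoulos [EHS15] for computing nets and greedy permutations in sparse graphs. It starts Dijkstra searches from vertices taken in random order, and cuts each search off wherever an earlier one did at least as well. Each vertex is then relabeled only $O(\log n)$ times. They apply this primitive at a geometric sequence of scales. The primitive goes back to Cohen [Coh97], who used it to estimate the sizes of balls, and to Mendel and Schwob [MS09], who used it to compute the random partitions of Călinescu *et al.* [CKR04].

We use it to pack many small trees into a graph metric, again one scale at a time. The difficulty is that there may be too many nearby pairs of points to list. Suppose that each partial tree attaches itself to the first search that reaches it. If few searches can reach it, then it has a constant chance of making the right choice. If many can, then it attaches to one of the few early searches, and many partial trees meet at one vertex. This is a failure for the packing problem. For the Steiner tree problem it is a success, because the trees that meet can be joined there.

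### 1.3. New results

**Packing trees in a sparse graph.** In Section 3 we consider a fixed tree pattern that has many disjoint copies in a graph metric. In near-linear time, we find either a constant fraction as many copies, or comparably many groups of partial copies that meet at a vertex.

**Steiner trees in near-linear time.** In Section 4 we compute a $(\ln4+\varepsilon)$-approximate Steiner tree in $O(m\log^6n)$ expected time, for every fixed $\varepsilon>0$. This improves Mehlhorn's ratio of $2$ for near-linear time. We use the potential function of [GORZ12, TZ22] unchanged. What is new is a way of lowering it by $\Omega(\mathrm{OPT}/\log n)$ in one near-linear time step.

For an $n$-point metric given by its distance matrix, the running time is $O(n^2\log^6n)$. This is optimal up to logarithmic factors, as Chen, Khanna and Tan [CKT23] proved that every constant ratio below $5/3$ requires $\Omega(n^2)$ distance queries.

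**Steiner trees in parallel.** In Section 5 we obtain the ratio $\ln 4+\varepsilon$ in RNC. The best earlier parallel ratio that we know of is $5/3+\varepsilon$ [PS00].

Throughout, $\varepsilon\in(0,1/2]$ is fixed, and the constants in asymptotic notation may depend on it. The exponent of the logarithm does not. We charge unit time for an arithmetic operation on reals and for drawing a uniform or exponential random variable. *High probability* means $1-n^{-c}$ for any desired constant $c$.

## 2. Searching a sparse graph in random order

This section states the search of [Coh97, MS09, EHS15] in the weighted form that we need. We are given a radius $r\ge0$ and at most $n$ **sources**. Each source $a$ is located at a vertex, possibly shared with other sources, and has a weight $w(a)\ge1$. The total weight $W$ is $n^{O(1)}$.

Each source draws an independent exponential random variable of rate $w(a)$, called its **clock**. We set $\delta(v)=\infty$ for all $v$, and do the following for each source $a$, in increasing order of clocks.

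1. Run Dijkstra's algorithm from $a$, but let a vertex $v$ enter the queue only if its tentative distance is at most $r$ and is smaller than $\delta(v)$.
2. When $v$ leaves the queue, set $\delta(v)$ to its tentative distance. If $\delta(v)$ was infinite until now, set $\mathrm{first}(v)=a$.

**Lemma 2.1.** *At the end, $\mathrm{first}(v)$ is the source with the smallest clock among those within distance $r$ of $v$, and it is undefined if there are none. The expected running time is $O(m\log^2n)$.*

*Proof.* We claim that after each search, $\delta(v)$ is the distance from $v$ to the nearest processed source if that distance is at most $r$, and is infinite otherwise. Suppose that the new source $a$ is within distance $r$ of $v$ and is strictly closer to $v$ than every earlier source. By the triangle inequality, the same holds for every vertex on a shortest path from $a$ to $v$. So the search is not cut off along this path, and it labels $v$ correctly. No other vertex enters the queue. This proves the claim, and with it the first assertion.

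Fix $v$, and list the sources $a_1,a_2,\ldots$ by distance from $v$. The source $a_j$ can change $\delta(v)$ only if its clock is the smallest among those of $a_1,\dots,a_j$. The expected number of changes is therefore at most
$$\sum_j\frac{w(a_j)}{w(a_1)+\dots+w(a_j)}\le1+\ln W=O(\log n).$$
Each change costs $O(\deg(v)\log n)$ time. ∎

**Lemma 2.2** (after Cohen [Coh97]). *In $O(m\log^3n)$ expected time, one can estimate for every vertex $v$ the total weight of the sources within distance $r$ of $v$. Each estimate is zero or lies in $[1,W]$. With high probability, all the estimates are correct within a factor of $2$.*

*Proof.* Let $\lambda$ be the weight in question. The case $\lambda=0$ is detected exactly. Otherwise, the clock of $\mathrm{first}(v)$ is exponential with rate $\lambda$. It is below $1/(2\lambda)$ with probability less than $0.4$, and above $2/\lambda$ with probability less than $0.4$. Repeat the search $O(\log n)$ times, take the reciprocal of the median clock, and clamp it to $[1,W]$. Chernoff's inequality gives the claim. ∎

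## 3. Packing a tree pattern

In this section $q$, $K\ge2$ and $\alpha>0$ are constants, and all hidden constants depend only on them.

A **pattern** is a rooted tree $T$ with at most $q$ nodes, in which the edge from each non-root node $x$ to its parent has a length $\ell_x\ge0$. A **leaf** is a non-root node without children. An **instance** assigns to each node $x$ a set $A_x$ of at most $n$ **sites**, each located at a vertex of $G$. Some nodes are **limited**, and the sites of a limited node are partitioned into **blocks**. Sites and blocks of different nodes are regarded as different objects.

An **embedding** chooses a site for each node, so that the sites of $x$ and of its parent are within distance $\ell_x$, for every non-root $x$. A **packing** is a set of embeddings in which no block is used twice.

A **bouquet** at a non-root node $x$ consists of a vertex, its *center*, and $K$ embeddings of the subtree rooted at $x$, its *petals*. Each petal must place $x$ within distance $\ell_x$ of the center. A family of bouquets at $x$ is **disjoint** if no block is used by two petals, whether of the same bouquet or of different ones.

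We are given an integer $1\le M\le n$ such that every limited node has at most $M$ blocks, and we hope that a packing of size at least $\alpha M$ exists. We first make every node limited, and then remove the leaves one by one.

### 3.1. Counting embeddings

**Lemma 3.1.** *In $O(m\log^3n)$ expected time, one can estimate for every site the number of embeddings that use it. With high probability, all the estimates are correct within a factor of $\kappa=2^q$.*

*Proof.* Let $xy$ be an edge of $T$, of length $\ell$, taken in either direction. Let $f_{xy}(v)$ count the embeddings of the part of $T$ on the side of $x$ that place $x$ within distance $\ell$ of the vertex $v$. Then
$$f_{xy}(v)=\sum_{a\in A_x,\ d(a,v)\le\ell}\ \prod_{z}f_{zx}(a),$$
where $z$ ranges over the neighbors of $x$ other than $y$. The number of embeddings that use $a\in A_x$ is the product of $f_{zx}(a)$ over all neighbors $z$ of $x$.

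Evaluate the fewer than $2q$ functions in order of the size of their side. For each, apply Lemma 2.2 with the non-zero estimated products as weights. By induction, if the side of $x$ has $j$ nodes, then the estimates of $f_{xy}$ are zero or in $[1,n^j]$, and with high probability they are correct within a factor of $2^j$. ∎

### 3.2. Thinning out the sites of a node

Let $y$ be a node that is not limited, and suppose that some other node is limited. We compute a fractional packing by repeated doubling, a standard method for packing problems (compare [LN93]), and then sample the sites of $y$ from it.

Let $L=\lceil q\log_2n\rceil$. Initially every block is *alive* and every embedding has weight zero. The **load** of a site or block is the total weight of the embeddings that use it. For $t=0,\dots,L$, we do the following.

1. Add $2^{t-L}$ to the weight of every embedding whose blocks are all alive. This is done only implicitly: we apply Lemma 3.1 with the dead blocks removed, and update the estimated loads.
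2. Kill every block whose estimated load is at least $1/\kappa$.

Finally, draw $M$ sites of $y$ independently, with probabilities proportional to their estimated loads. Replace $A_y$ by these $M$ samples, regarded as distinct sites, and make $y$ limited with each sample forming its own block. If all the estimated loads are zero, make $A_y$ empty.

**Lemma 3.2.** *This procedure takes $O(m\log^4n)$ expected time. If the instance had a packing of size $\mu\ge\alpha M$, then with probability $\Omega(1)$ the new instance has a packing of size $\Omega(M)$.*

*Proof.* The time bound follows from Lemma 3.1. Assume that all its estimates are correct within a factor of $\kappa$. Then so are all estimated loads.

No block ever has load more than $3$. Indeed, there are at most $n^q$ embeddings, so round $0$ adds at most $1$. A block that is alive at the start of a later round has load less than $1$. That round adds at most twice what the previous round added, and hence less than $2$. The load of a dead block does not change.

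At the end, every embedding uses a dead block, since otherwise it would have gained weight $1$ in round $L$, killing its blocks. So there are at least $\mu$ dead blocks, each of load at least $\kappa^{-2}$. An embedding uses at most $q$ blocks, so the total weight $Z$ of all embeddings satisfies $Z\ge\mu/(q\kappa^2)$.

For the analysis, extend each sampled site independently to a random embedding that uses it, chosen in proportion to weight. The loads of the sites of $y$ sum to $Z$. Thus an embedding of weight $z$ is obtained with probability at most $\kappa^2z/Z$, and a given block is used with probability at most $3\kappa^2/Z$. Two of these embeddings therefore share a block with probability at most $3q\kappa^2/Z$.

Consider the first $J=\min\{M,\lceil Z/(6q\kappa^2)\rceil\}=\Omega(M)$ of them. Each shares a block with an earlier one with probability at most $1/2$. Those that do not share one form a packing of the new instance, in which each uses its own sample at $y$. This packing has size at most $J$ and expected size at least $J/2$. Its size is therefore at least $J/4$ with probability at least $1/3$. ∎

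### 3.3. Attaching a leaf to its parent

Now suppose that every node is limited. Let $x$ be a leaf whose parent $y$ has only singleton blocks. We perform the following steps.

1. Run the search of Section 2 with radius $\ell_x$, using the sites of $y$ as sources of weight $1$.
2. Say that a source *reaches* a block of $x$ if it is within distance $\ell_x$ of some site of that block. Each block that is reached *joins* the source with the smallest clock that reaches it, and records one of its own sites within distance $\ell_x$ of that source. Both are found by inspecting $\mathrm{first}(\cdot)$ at the sites of the block.
3. The blocks that joined one source form its *group*. Call a group **large** if it has at least $K$ blocks, and **small** otherwise. Each source with a non-empty small group *keeps* one of its blocks, chosen uniformly at random.
4. Delete the sites of $y$ that keep no block, and delete $x$ from the pattern.

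The expected time is $O(m\log^2n)$.

**Lemma 3.3.** *Suppose that the instance had a packing of size $\mu\ge\alpha M$. Then with probability $\Omega(1)$, either $\Omega(M)$ blocks lie in large groups, or the new instance has a packing of size $\Omega(M)$.*

*Proof.* Fix such a packing. Its embeddings pair $\mu$ distinct blocks of $x$ with $\mu$ distinct sites of $y$. Call these blocks *planted*, and call the site paired with a planted block its *partner*.

Let $B$ be the number of blocks in large groups, and let $\mu'$ be the number of planted blocks kept by their partners. The corresponding $\mu'$ embeddings restrict to a packing of the new instance. Since $B+\mu'\le M$, it suffices to prove that $\mathbf E[B+\mu']=\Omega(M)$. Set $D=8K/\alpha$.

First suppose that at least half of the planted blocks are reached by at most $D$ sources. Such a block joins its partner with probability at least $1/D$. If it does, then either it lies in a large group, or it is kept with probability at least $1/K$. Hence $\mathbf E[B+\mu']\ge\mu/(2DK)$.

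Otherwise, at least half of the planted blocks are reached by more than $D$ sources. Call a source *early* if its clock is at most $1/D$. Each of these blocks joins an early source with probability at least $1-1/e>1/2$. On the other hand, the expected number of early sources is at most $M/D$. Their small groups therefore hold at most $KM/D\le\mu/8$ blocks in expectation. Hence $\mathbf E[B]\ge\mu/4-\mu/8=\mu/8$. ∎

Putting the two procedures together gives the following.

**Theorem 3.4.** *Consider an instance with at least two nodes, whose limited nodes are exactly its leaves, each with at most $M$ blocks. In $O(m\log^4n)$ expected time one can compute a packing and, for each non-root node $x$, a disjoint family of bouquets at $x$. If the instance has a packing of size at least $\alpha M$, then with probability $\Omega(1)$ one of these outputs has $\Omega(M)$ members.*

*Proof.* Thin out each non-leaf node in turn, including the root. Then attach the nodes to their parents, children before parents, until only the root remains.

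When a node $x$ is attached, all its children have already been deleted. By following the kept blocks and recorded sites downward, each block of $x$ that joined a source determines an embedding of the original subtree of $x$. Different blocks of $x$ give embeddings that share no block, because a block joins at most one source.

Split each large group into sets of $K$ blocks, discarding the remainder. Each set gives a bouquet centered at the group's source. This yields a disjoint family of at least $B/(2K)$ bouquets at $x$, where $B$ is the number of blocks in large groups. In the same way, the sites of the root that remain at the end give a packing of the original instance. These outputs are valid regardless of the random choices.

There are at most $2q$ steps. Apply Lemmas 3.2 and 3.3 to them in turn, each time with a smaller constant in place of $\alpha$. With probability $\Omega(1)$, either some step produces $\Omega(M)$ bouquets, or a packing of size $\Omega(M)$ survives every step. In the latter case $\Omega(M)$ sites of the root remain. ∎

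## 4. Approximate Steiner trees in a sparse graph

Let $\rho=\ln4$, and let $H_i=1+1/2+\dots+1/i$, with $H_0=0$.

A **component** is a tree with at least two nodes, whose nodes are placed at vertices of $G$. Its degree-one nodes must be placed at distinct terminals, which we call *its terminals*. Each edge $f$ has a length $\ell(f)$ that is at least the distance between its ends. We write $\ell(\cdot)$ also for the total length of a component or of a family of components. We need two known results.

**Theorem 4.1** (Mehlhorn [Meh88]). *Given $N\subseteq V$, one can compute in $O(m+n\log n)$ time a minimum spanning tree of the metric $(N,d)$, and a tree of $G$ that contains $N$ and is no longer than it. For $N=R$, the length of the former is at most $2\,\mathrm{OPT}$.*

**Theorem 4.2** (Borchers and Du [BD97]). *For every integer $s\ge1$ there is a family of components, each with at most $2^s$ terminals, whose total length is at most $(1+1/s)\mathrm{OPT}$ and whose terminal sets form a connected hypergraph on $R$.*

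### 4.1. Witness trees and prices

We first recall the local search framework of Traub and Zenklusen [TZ22]. A **witness tree** of a component $C$ is a spanning tree on its terminals. Each witness edge is routed along the path in $C$ between its ends. We write $\chi(f)$ for the number of routes that use an edge $f$.

**Lemma 4.3** (Byrka *et al.* [BGRS13]). *Every component $C$ has a witness tree with $\sum_f\ell(f)H_{\chi(f)}\le\rho\,\ell(C)$.*

*Proof.* Root $C$ at one of its terminals $\sigma$. By suppressing nodes of degree two and adding edges of length zero, assume that every internal node has two children. Let each internal node pick one child uniformly at random, and let $t(x)$ be the terminal reached from $x$ by following the picks. For each internal node $x$, with unpicked child $x'$, take the witness edge $t(x)t(x')$. Also join $\sigma$ to $t(x_0)$, where $x_0$ is its child. These edges form a spanning tree.

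For an edge $f$, the number $\chi(f)-1$ is the length of the run of picked edges that starts at $f$ and goes upward. Thus $\Pr[\chi(f)\ge i]\le2^{1-i}$, and $\mathbf E[H_{\chi(f)}]\le\sum_{i\ge1}2^{1-i}/i=\ln4$. ∎

All our components have constant size, so such a witness tree can be found by exhaustive search.

A **state** consists of stored components and a spanning tree $S$ on $R$, each edge $e$ of which is routed along a path $P(e)$ in one stored component. Now $\chi(f)$ counts the edges of $S$ routed through $f$. The **cost** of the state, its **potential**, and the **price** of an edge $e\in S$ are, respectively,
$$\omega=\sum_{f:\,\chi(f)\ge1}\ell(f),\qquad \Phi=\sum_f\ell(f)H_{\chi(f)},\qquad p(e)=\sum_{f\in P(e)}\frac{\ell(f)}{\chi(f)}.$$
The prices sum to $\omega$, and $\omega\le\Phi$. The edges with $\chi(f)\ge1$ connect the set $N\supseteq R$ of their endpoints. So Theorem 4.1 turns a state into a Steiner tree of length at most $\omega$. In particular, $\omega\ge\mathrm{OPT}$.

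To **apply** a family $\mathcal F$ of components, store them with the witness trees of Lemma 4.3, and give the new witness edges price zero. Replace $S$ by a minimum-price spanning tree $S'$ of the old and new edges. Then discard the components that carry no edge of $S'$, and recompute the prices. Let $\mathrm{drop}(\mathcal F)$ be the total old price of $S\setminus S'$, and let
$$\mathrm{gain}(\mathcal F)=\mathrm{drop}(\mathcal F)-\rho\,\ell(\mathcal F).$$

**Lemma 4.4** ([TZ22]). *Applying $\mathcal F$ lowers $\Phi$ by at least $\mathrm{gain}(\mathcal F)$.*

*Proof.* Removing $j$ of the $\chi(f)$ routes through $f$ lowers $H_{\chi(f)}$ by at least $j/\chi(f)$. So the contribution of the old components falls by at least $\mathrm{drop}(\mathcal F)$. The new components contribute at most $\rho\,\ell(\mathcal F)$. ∎

For $t>0$, the **$t$-clusters** are the connected pieces into which $R$ falls when the edges of price at least $t$ are removed from $S$. They get coarser as $t$ grows. Let $c(t)$ be their number. Let $c_{\mathcal F}(t)$ be the number that remain after merging, for each component of $\mathcal F$, the $t$-clusters that contain its terminals. The trees $S$ and $S'$ have, respectively, $c(t)-1$ and $c_{\mathcal F}(t)-1$ edges of price at least $t$, with prices taken before they are recomputed. Therefore
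$$\omega=\int_0^\infty(c(t)-1)\,dt,\qquad \mathrm{drop}(\mathcal F)=\int_0^\infty\bigl(c(t)-c_{\mathcal F}(t)\bigr)\,dt.\tag{1}$$
A similar level-by-level view of the savings over a spanning tree is taken in [CKT23].

### 4.2. Many improvements at a single scale

Set
$$s=\lceil3/\varepsilon\rceil,\qquad k=2^s,\qquad g=\lceil96k/\varepsilon\rceil,\qquad \eta=\frac{\varepsilon}{8kg}.$$
Consider a rooted tree with at most $2k$ nodes and fewer than $k$ leaves, whose root has exactly one child. Give each non-root node $x$ an integer $r_x\ge0$, and each leaf $i$ a **height** $h_i\in\{1,\dots,g\}$. Writing $T_x$ for the subtree rooted at $x$, define
$$\mathrm{val}(x)=\sum_{\text{leaves } i\in T_x}h_i\;-\;\rho\sum_{y\in T_x}r_y .$$
We call the tree a **shape** if $\mathrm{val}(x)\ge1$ for *every* non-root node $x$. Informally, each branch pays for itself, which is what will make bouquets useful. In a shape every $r_x$ is at most $kg$, so there are only a constant number of shapes.

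A **placement** of a shape at scale $u$ maps its nodes to vertices, so that the root and the leaves go to terminals and each non-root node $x$ is within distance $ur_x$ of its parent. It is **separated** if, for each $j=1,\dots,g$, the root and the leaves of height at least $j$ lie in pairwise different $ju$-clusters. Two placements are **independent** if they put each leaf $i$ into different $h_iu$-clusters. Let
$$\mathcal U=\{\omega/2^i : i\in\mathbb Z,\ 0\le i\le\log_2(4n/\eta)\}.$$

**Lemma 4.5.** *Suppose that $\omega>(\rho+\varepsilon)\mathrm{OPT}$. Then there are a shape and a scale $u\in\mathcal U$, with $u\,c(u)=\Omega(\omega/\log n)$, such that the shape has $\Omega(c(u))$ separated and pairwise independent placements at scale $u$.*

*Proof.* Take the components of Theorem 4.2 and suppress their degree-two nodes, so that each has fewer than $2k$ nodes. Fix a terminal $\tau_0$. Order the components so that each has a terminal that is $\tau_0$ or belongs to an earlier component, and root it at that terminal. List the terminals in order of first appearance, starting with $\tau_0$. Each terminal $\tau\ne\tau_0$ is *new* in exactly one component, and it is listed after the root of that component.

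*Heights.* For $\tau\neq\tau_0$, let $h(\tau)$ be the minimum, over all earlier terminals $\tau'$, of the largest price on the path in $S$ from $\tau$ to $\tau'$. Then $\tau$ is the first terminal of its $t$-cluster if and only if $t\le h(\tau)$. Exactly $c(t)-1$ terminals other than $\tau_0$ are first in their $t$-clusters. So (1) gives $\sum_{\tau\ne\tau_0}h(\tau)=\omega$.

*Rounding.* For a component $C$, let $h(C)$ be the sum and $h^*$ the maximum of $h$ over its new terminals. Discard $C$ if $h(C)=0$. Otherwise, choose $u_C=\omega/2^i$, with $i\ge0$, such that $h^*/g\le u_C<2h^*/g$. Give each new terminal $\tau$ the height $\lfloor h(\tau)/u_C\rfloor\le g$, and give all other nodes height zero. For each non-root node $x$, set $r_x=\lceil\ell(f)/u_C\rceil$, where $f$ is the edge to its parent. Define $\mathrm{val}$ as above. The value of the whole tree, meaning the value of the child of the root, is at least
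$$\frac{h(C)-\rho\,\ell(C)}{u_C}-k-2k\rho.$$

*Pruning.* While some non-root node has value less than $1$, delete it together with its subtree. There are at most $2k$ deletions, and each lowers the value of the whole tree by less than $1$. If only the root remains, discard $C$. Otherwise, every remaining leaf has value at least $1$, so it is a new terminal of positive height. What remains is then a shape together with a placement at scale $u_C$, and we say that $C$ *survives*.

A leaf of height at least $j$ is the first terminal of its $ju_C$-cluster, and the root is listed before it. So this placement is separated. Different components have different new terminals, so survivors with the same shape and scale are independent.

Let $v_C\le kg$ be the value of a survivor. For a discarded component, read $u_Cv_C$ as zero. Since $k+2k\rho+2k\le6k$ and $6ku_C\le12k\,h(C)/g\le\varepsilon h(C)/8$, every component satisfies
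$$u_Cv_C\ge(1-\varepsilon/8)\,h(C)-\rho\,\ell(C).$$
Using $\rho/s\le\varepsilon/2$ and $\rho+\varepsilon\le2$, we also have
$$\rho\sum_C\ell(C)\le(\rho+\varepsilon/2)\,\mathrm{OPT}\le\frac{\rho+\varepsilon/2}{\rho+\varepsilon}\,\omega\le(1-\varepsilon/4)\,\omega.$$
Summing over $C$ gives $\sum_Cu_Cv_C\ge\varepsilon\omega/8$. Hence, if $\nu_u$ is the number of survivors of scale $u$, then
$$\sum_uu\,\nu_u\ge\eta\,\omega.\tag{2}$$

*Choosing the scale.* There are at most $n$ survivors, so the scales outside $\mathcal U$ contribute at most $\eta\omega/4$ to (2). Each survivor of scale $u$ has a leaf that is first in its $u$-cluster and is not $\tau_0$. Thus $\nu_u\le c(u)-1$, and $c(u)\le2(c(u)-1)$ whenever $\nu_u>0$. Moreover,
$$\sum_uu\,(c(u)-1)=\sum_{e\in S}\ \sum_{u\le p(e)}u\le2\omega.$$
So the scales with $\nu_u<\eta\,c(u)/16$ also contribute at most $\eta\omega/4$. It follows that some $u\in\mathcal U$ has both $\nu_u\ge\eta\,c(u)/16$ and
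$$u\,c(u)\ge u\,\nu_u\ge\frac{\eta\,\omega}{2|\mathcal U|}.$$
Take the most common shape among the survivors of this scale. ∎

### 4.3. The algorithm

We use color coding [AYZ95] to keep different improvements from interfering with each other. A **trial** consists of the following steps.

1. Choose a scale $u\in\mathcal U$ and a shape, uniformly at random. Number the leaves $1,2,\ldots$, give the root the number $0$, and set $h_0=g$.
2. For each $j=1,\dots,g$, give each $ju$-cluster a random *$j$-color* in $\{0,\dots,k-1\}$, uniformly and independently. A terminal is **eligible** for $i$ if, for every $j\le h_i$, its $ju$-cluster has $j$-color $i$.
3. Form an instance whose pattern is the shape, with $\ell_x=ur_x$. The sites of the root are the terminals eligible for $0$. The sites of leaf $i$ are the terminals eligible for $i$, partitioned into blocks according to their $h_iu$-clusters. Every other node has one site at each vertex. Only the leaves are limited.
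4. Run the algorithm of Theorem 3.4, with $q=2k$, $K=g+1$ and $M=c(u)$. Each leaf has at most $c(h_iu)\le M$ blocks, as required.
5. View each embedding and each bouquet as a component, with edge lengths taken from the pattern. In a bouquet at $x$, the center is joined to each petal by an edge of length $\ell_x$. Compute the gain of each output family, and apply the best one if its gain is positive.

**Lemma 4.6.** *Every output $\mathcal F$ of step 4 is a family of components, and $\mathrm{gain}(\mathcal F)\ge u|\mathcal F|$.*

*Proof.* Fix $j\in\{1,\dots,g\}$. Call a placed leaf in $\mathcal F$ *active* if its height is at least $j$, and let $N_j$ be the number of active leaves.

Active leaves lie in pairwise different $ju$-clusters. If two of them have different numbers, then their clusters have different $j$-colors. If they have the same number $i$, then they lie in different blocks, that is, in different $h_iu$-clusters, and $j\le h_i$. Also, no active leaf shares a $ju$-cluster with a placed root, since the cluster of a root has $j$-color $0$.

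For $j=1$, this shows that the degree-one nodes of each member of $\mathcal F$ are at distinct terminals, so the members are components. The same separations hold for the $t$-clusters with $(j-1)u<t\le ju$, since these refine the $ju$-clusters. Note also that $\sum_jN_j$ is the total height of all the placed leaves.

Suppose that $\mathcal F$ is the packing. Every $t$-cluster that holds an active leaf is merged with one that does not, so $c(t)-c_{\mathcal F}(t)\ge N_j$. By (1), $\mathrm{drop}(\mathcal F)\ge u\sum_jN_j$. Therefore $\mathrm{gain}(\mathcal F)\ge u|\mathcal F|\,\mathrm{val}(x_0)\ge u|\mathcal F|$, where $x_0$ is the child of the root.

Suppose instead that $\mathcal F$ consists of bouquets at $x$. Each bouquet merges the $t$-clusters of its own active leaves into one, so $c(t)-c_{\mathcal F}(t)\ge N_j-|\mathcal F|$. By (1), $\mathrm{drop}(\mathcal F)\ge u\bigl(\sum_jN_j-g|\mathcal F|\bigr)$. Therefore
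$$\mathrm{gain}(\mathcal F)\ge u|\mathcal F|\,\bigl(K\,\mathrm{val}(x)-g\bigr)\ge u|\mathcal F|.\qquad∎$$

**Lemma 4.7.** *A trial takes $O(m\log^4n)$ expected time and never increases $\Phi$. If $\omega>(\rho+\varepsilon)\mathrm{OPT}$, then with probability $\Omega(1/\log n)$ it lowers $\Phi$ by $\Omega(\mathrm{OPT}/\log n)$.*

*Proof.* A state stores fewer than $n$ components, and an output family has at most $n$, all of constant size. So, apart from step 4, a trial makes a constant number of connectivity and minimum spanning tree computations on $O(n)$ edges. The potential does not increase, by Lemma 4.4.

With probability $\Omega(1/\log n)$, step 1 chooses the shape and scale of Lemma 4.5. Consider the $\Omega(M)$ placements of that lemma. There are at most $M$ of them, by independence. Each becomes an embedding if at most $kg$ colors take prescribed values. Since the placement is separated, these prescriptions concern different pairs of a level $j$ and a $ju$-cluster. They all hold with probability at least $k^{-kg}$.

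Thus the expected number of placements that become embeddings is $\Omega(M)$. As this number never exceeds $M$, it is $\Omega(M)$ with probability $\Omega(1)$. By independence, these embeddings form a packing.

By Theorem 3.4, with probability $\Omega(1)$ some output then has $\Omega(M)$ members. By Lemma 4.6, its gain is $\Omega(uM)=\Omega(\omega/\log n)$. Now apply Lemma 4.4 and $\omega\ge\mathrm{OPT}$. ∎

This brings us to the main result.

**Theorem 4.8.** *Fix $\varepsilon>0$. Given a connected graph with $n$ vertices, $m$ edges and non-negative edge lengths, and a set of terminals, one can compute in $O(m\log^6n)$ expected time a Steiner tree whose length is at most $(\ln4+\varepsilon)\mathrm{OPT}$ with high probability.*

*Proof.* Start with the minimum spanning tree of $(R,d)$, storing each of its edges as a separate component. Then $\Phi=\omega\le2\,\mathrm{OPT}$. If $\omega=0$ we are done, so assume that $\mathrm{OPT}>0$. Perform $\Gamma\log^2n$ trials, for a large constant $\Gamma$, and remember the state of smallest cost. Convert that state into a Steiner tree using Theorem 4.1.

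By Lemma 4.7 there is a constant $\gamma>0$ with the following property. As long as every state seen so far has cost more than $(\rho+\varepsilon)\mathrm{OPT}$, the next trial lowers $\Phi$ by at least $\gamma\,\mathrm{OPT}/\log n$ with probability at least $\gamma/\log n$, whatever happened before.

Since $\Phi\ge0$, such a decrease can happen at most $(2/\gamma)\log n$ times. So the probability of never seeing a state of cost at most $(\rho+\varepsilon)\mathrm{OPT}$ is at most the probability that a binomial variable of mean $\gamma\Gamma\log n$ is at most $(2/\gamma)\log n$. For large $\Gamma$, Chernoff's inequality bounds this by $n^{-\Omega(\Gamma)}$. ∎

## 5. Approximate Steiner trees in parallel

The algorithm has only polylogarithmically many adaptive steps. It can therefore be run in parallel once the distance matrix is available.

**Theorem 5.1.** *For every fixed $\varepsilon>0$, a $(\ln4+\varepsilon)$-approximate Steiner tree in a graph with non-negative integer edge lengths can be computed in RNC.*

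*Proof.* Compute all distances and shortest paths by repeated squaring. With the distance matrix, the sums of Lemma 2.2 can be evaluated exactly in NC. In Section 3.3, draw a random permutation of the sources, and find each $\mathrm{first}(v)$ by taking a minimum. For Theorem 4.1, compute a minimum spanning tree from the matrix, expand its edges into shortest paths, and take a spanning tree of their union.

What remains is $O(\log^2n)$ trials, each with $O(\log n)$ rounds. Each round consists of arithmetic, sampling, sorting, connectivity and minimum spanning tree computations, and searches of constant size. All of these can be done in polylogarithmic depth with polynomial work. The sampling can be carried out with fair coins, up to a negligible error.

The analysis of Section 4 uses only that $\ln4\le\rho\le1.4$. So we may take $\rho$ to be a rational number slightly above $\ln4$, and adjust $\varepsilon$. Each trial then lengthens the numbers involved by $O(\log n)$ bits. ∎

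## 6. Conclusions

We have shown that the ratio $\ln4+\varepsilon$ for Steiner trees can be attained in near-linear time on arbitrary weighted graphs, and also in RNC. The algorithm is of theoretical interest only. The constant in our analysis is triply exponential in $1/\varepsilon$, and we made no effort to reduce the number of logarithmic factors.

Several questions remain. One is whether a ratio below $2$ can be obtained deterministically in near-linear time. Another is whether near-linear work and polylogarithmic depth can be achieved together; our parallel algorithm has polynomial work. Finally, Theorem 3.4 does not refer to Steiner trees, and it may apply to other network design problems in which partial solutions that meet at a vertex can be profitably joined.
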